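\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\Or}{\mathcal O}
\newcommand{\U}{\mathcal U}
\newcommand{\PP}{\mathcal P}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}
\renewcommand{\i}{\mathrm i}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Existence and multiplicity of perfect t-embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finite planar bipartite graphs have a perfect t-embedding. The answer consists of two matching conditions and does not depend on the edge weights. If the outer face has degree $2n$, the perfect t-embeddings are counted, up to Lorentz transformations, by a topological degree of absolute value $n-1$. In particular, generic weights give at least $n-1$ of them. For uniform lozenge tilings of an arbitrary hexagon we show that there is exactly one if the hexagon is regular and exactly two otherwise. We prove that they are structurally rigid and that the graphs of their origami maps converge to maximal surfaces in $\R^{2,1}$.
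\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The dimer model picks a random perfect matching, or \emph{dimer cover}, of a weighted planar bipartite graph. On large graphs the fluctuations of its height function are expected to form a Gaussian free field, in a conformal structure that depends on the boundary conditions~\cite{KO07}. Chelkak, Laslier and Russkikh~\cite{CLR2} proposed to read this structure off a drawing of the dual graph, called a \emph{perfect t-embedding}. It is a t-embedding in the sense of~\cite{KLRR,CLR1} whose boundary is circumscribed about a circle and whose edges bisect the boundary angles. They proved convergence of the gradients of the height correlations, assuming that such drawings exist, are regular enough, and lift to surfaces that approach a maximal surface. They conjectured that every sufficiently nondegenerate graph has a perfect t-embedding.

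Existence is known when the outer face has degree four~\cite{KLRR,CLR2}. Aztec diamonds and tower graphs are studied in~\cite{CR,BNR23,BNR25,KV25}. Berggren, Nicoletti and Russkikh~\cite{BNR24} went beyond degree four: they used symmetry to construct a perfect t-embedding of the uniformly weighted regular hexagon, and found its scaling limit. Galashin~\cite{Gal24} proved that nondegenerate graphs have t-embeddings, not necessarily perfect; a probabilistic construction is developed in~\cite{BLR26}. He also proved existence and uniqueness for a T-dual variant of perfect t-embeddings, and pointed out that this does not settle the original problem~\cite[Theorem 9.17, Remark 9.19]{Gal24}. For the original problem he gave negative examples, including a graph with six boundary vertices and four inequivalent perfect t-embeddings~\cite[Example 9.22]{Gal24}.

In this paper we solve the existence problem, by a necessary and sufficient condition. We also show that uniqueness fails for generic weights whenever the outer face has degree larger than four. Finally, we extend the construction and the bulk asymptotics of~\cite{BNR24} to hexagons with arbitrary side lengths.

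\subsection{Main results}
Throughout, $G$ is a finite, simple, $2$-connected plane bipartite graph with black vertices $B$, white vertices $W$, and $|B|=|W|$. Its outer face has degree $2n$. The vertices on this face are \emph{boundary} vertices. The others are \emph{inner}; they form the sets $B_\inn,W_\inn$ and induce the subgraph $G_\inn$. Consider the following conditions.
\begin{enumerate}
\item[(C1)] The graph $G_\inn$ has a dimer cover. So does the subgraph induced by the inner vertices together with any one black and any one white boundary vertex.
\item[(C2)] Every nonempty set $Y$ of inner vertices of one color has at least $|Y|+2$ neighbors in $G$.
\end{enumerate}
The empty graph counts as having a dimer cover.

\begin{theorem}\label{thm:main}
If $G$ is not a cycle, the following are equivalent.
\begin{enumerate}
\item[(i)] $G$ has a perfect t-embedding for some positive edge weights.
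\item[(ii)] $G$ has a perfect t-embedding for all positive edge weights.
\item[(iii)] $G$ satisfies \textup{(C1)} and \textup{(C2)}.
\end{enumerate}
\end{theorem}

A cycle has perfect t-embeddings for all weights, see Remark~\ref{rmk:cycle}. Condition (C2) is a surplus condition of the kind used in~\cite{Gal24} for general t-embeddings. Condition (C1) is the additional cost of perfectness. For $n\ge3$ it excludes, for instance, boundary vertices of degree two.

Lorentz transformations act on perfect t-embeddings, so we count equivalence classes; these are defined in Section~\ref{sec:gauge}.

\begin{theorem}\label{thm:count}
Assume \textup{(C1)} and \textup{(C2)}. The equivalence classes of perfect t-embeddings are in bijection with the critical points of the function $\Phi$ of \eqref{eq:Phi} on an open subset of $\R^{2n-4}$. The critical set is compact, and $\nabla\Phi$ has degree $(-1)^n(n-1)$. For an open set of weights of full measure, the number of classes is finite and at least $n-1$.
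\end{theorem}

We now turn to lozenge tilings. Let $a=(a_1,a_2,a_3)$ be positive integers and $s=a_1+a_2+a_3$. Take the honeycomb graph of the $a_1\times a_2\times a_3$ hexagon. For each side add one vertex, joined to all triangles along that side, and join the six new vertices in a cycle. The resulting graph $H_a$ is the \emph{reduced hexagon} with sides $a_k+1$. For $a_1=a_2=a_3=A-1$ it is the graph $H'_A$ of~\cite{BNR24}.

\begin{theorem}\label{thm:hex}
The graph $H_a$ has a perfect t-embedding for all positive weights. For uniform weights there is exactly one equivalence class if $a_1=a_2=a_3$, and there are exactly two otherwise.
\end{theorem}

Let $\mathcal D$ be the interior of the ellipse inscribed in the hexagon rescaled by $1/s$. In Section~\ref{sec:saddle} we define an explicit diffeomorphism $\zeta$ from $\mathcal D$ to the upper half plane $\HH$.

\begin{theorem}\label{thm:limit}
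Let $s\to\infty$ with each $a_k/s$ tending to a positive limit, and let $\T_s$ be perfect t-embeddings of the uniformly weighted graphs $H_a$. After replacing them by equivalent ones and passing to a subsequence, their boundaries converge to that of a nondegenerate tangential hexagon $\Omega$, and the following hold for $\T_s$ and the origami maps $\Or_s$.
\begin{enumerate}
\item There is a harmonic map $(z,\vartheta):\HH\to\C\times\R$ such that
\[(\T_s,\Or_s)(v)=(z,\vartheta)(\zeta(v/s))+o(1),\]
uniformly over faces $v$ with $v/s$ in a compact subset of $\mathcal D$.
\item The map $z$ is a diffeomorphism onto the interior of $\Omega$, and $(z,\vartheta)$ is a conformal parametrization of a space-like maximal surface in $\R^{2,1}$. The origami maps converge to $\vartheta\circ z^{-1}$ locally uniformly inside $\Omega$.
\item \textup{(Structural rigidity.)} On each compact subset of the interior of $\Omega$, the edge lengths of $\T_s$ are comparable to $1/s$ and the angles stay away from $0$ and $\pi$.
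\end{enumerate}
\end{theorem}

\begin{remark}
We do not analyze the frozen regions, which~\cite{BNR24} does in the regular case. Nor do we claim a new result on height fluctuations; for these see~\cite{Pet15,Hua26}.
\end{remark}

\subsection{Outline}
Section~\ref{sec:bg} fixes notation. Section~\ref{sec:crit} identifies perfect t-embeddings with critical points. This is a variational form of the reduction to boundary equations in~\cite[Section 4.1]{CLR2} and~\cite[Section 9]{Gal24}, and we make no claim to that reduction. The use of total positivity follows~\cite{Gal24}, and the corner counting is in the spirit of the proof of Tutte's theorem in~\cite{GGT}. The core of the paper is Section~\ref{sec:degree}, where we compute the degree, and Section~\ref{sec:nec}, where we prove necessity. Sections~\ref{sec:hex} and~\ref{sec:limit} treat hexagons.

\section{Background on perfect t-embeddings and origami maps}\label{sec:bg}

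Label the boundary vertices $o_1,\dots,o_{2n}$ counterclockwise, with $o_1$ white, and extend the labels periodically. In Sections~\ref{sec:bg}--\ref{sec:nec}, \emph{the index $j$ is even and the index $k$ is odd}, while $i$ is arbitrary. Sums without a range run over one period. For $z,z'\in\C$ we write $\det(z,z')=\Im(\bar zz')$.

\subsection{Perfect t-embeddings}
The augmented dual $G^*$ has one face for each vertex of $G$. Its boundary vertex shared by the faces $o_i$ and $o_{i+1}$ is denoted by $o_i^*$. A \emph{t-embedding} $\T$ is an orientation preserving embedding of $G^*$ with straight edges and convex faces of positive area, subject to two conditions. The edge lengths are gauge equivalent to the weights, and at each inner vertex the angles of each color sum to $\pi$.

Given real numbers $\psi_i$ with $\psi_{i+2n}=\psi_i+\pi$, put
\[
\phi_i=\psi_{i+1}-\psi_i,\qquad \beta_i=\psi_{i+1}-\psi_{i-1},\qquad \ell_i=\tan\phi_{i-1}+\tan\phi_i=\frac{\sin\beta_i}{\cos\phi_{i-1}\cos\phi_i}.
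\]
If all $|\phi_i|<\pi/2$ and all $\beta_i>0$, the points
\begin{equation}\label{eq:polygon}
z_i=\frac{\i e^{\i(\psi_i+\psi_{i+1})}}{\cos\phi_i},\qquad\text{which satisfy}\qquad z_i-z_{i-1}=-\ell_ie^{2\i\psi_i},
\end{equation}
form a star-shaped polygon with angles $\pi-2\phi_i$ whose sides lie on tangents to the unit circle. These are the (possibly nonconvex) tangential polygons of~\cite[Section 2.1]{CLR2}. A t-embedding is \emph{perfect} if $\T(o_i^*)=z_i$ for such a polygon and both faces at $z_i$ have angle $\pi/2-\phi_i$.

\begin{remark}\label{rmk:cycle}
If $G$ is a cycle, place the inner vertex of $G^*$ at the origin and take $\phi_i=\pi/(2n)+(-1)^it$. The alternating product of the lengths $1/\cos\phi_i$ takes every positive value as $t$ varies. So all weights are realized.
\end{remark}

\subsection{Coulomb gauges}\label{sec:gauge}
Let $K$ be a real Kasteleyn matrix, with rows indexed by $B$. We use Kasteleyn's theorem in the following form. Delete from $G$ some boundary vertices and possibly two vertices of a common face, leaving equally many of each color. Then the corresponding minor of $K$ is, up to sign, the partition function of what remains. Indeed, a cycle in the superposition of two dimer covers of that subgraph encloses an even number of vertices of $G$.

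We extend boundary values of functions and matrices \emph{antiperiodically}: they change sign when one index is shifted by $2n$. The product of the signs along the outer cycle is $(-1)^{n+1}$. Hence, after changing signs at vertices, we may assume
\[K(o_j,o_{j+1})>0>K(o_j,o_{j-1})\qquad\text{for all }j.\]

A \emph{Coulomb gauge} is a pair $F^\circ:W\to\C$, $F^\bullet:B\to\C$ with $KF^\circ=0$ on $B_\inn$ and $K^\top F^\bullet=0$ on $W_\inn$. It defines maps $\T$ and $\Or$ by
\[
d\T(bw^*)=F^\bullet(b)K(b,w)F^\circ(w),\qquad d\Or(bw^*)=F^\bullet(b)K(b,w)\overline{F^\circ(w)},
\]
where $b$ is to the right of the dual edge $bw^*$. Every t-embedding arises from a nowhere vanishing Coulomb gauge, unique up to $(cF^\circ,c^{-1}F^\bullet)$. Its \emph{origami map} $\Or$ is an isometry on each face~\cite{KLRR,CLR1}. The boundary values of a gauge are
\[
\lambda_k=F^\circ(o_k),\quad \lambda_j=(KF^\circ)(o_j),\qquad \mu_j=F^\bullet(o_j),\quad \mu_k=(K^\top F^\bullet)(o_k).
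\]
Closing up the boundary faces gives
\begin{equation}\label{eq:side}
\T(o_i^*)-\T(o_{i-1}^*)=(-1)^i\lambda_i\mu_i,\qquad \Or(o_i^*)-\Or(o_{i-1}^*)=(-1)^i\bar\lambda_i\mu_i .
\end{equation}

Two perfect t-embeddings are \emph{equivalent} if their functions $F^\circ$ differ by an invertible real-linear map of $\C$. This includes the rotations and Lorentz boosts of~\cite[Section 4.1]{CLR2}.

\subsection{Corners}
Let $F:W\to\C$ satisfy $KF=0$ on $B_\inn$, with boundary values $\lambda$. At each black vertex $b$, list the numbers $K(b,w)F(w)$ in counterclockwise order. If $b=o_j$, insert $-\lambda_j$ at the position of the outer face. Each of these cyclic lists sums to zero. A \emph{corner} is a pair of consecutive entries.

The $2n$ corners containing an inserted entry are \emph{outer}. Up to positive factors they are $(-\lambda_{j-1},-\lambda_j)$ and $(-\lambda_j,\lambda_{j+1})$. The remaining corners lie in inner faces. A face $f$ of degree $2m_f$ contains $m_f$ of them, and by the Kasteleyn condition the product of their ratios is real of sign $(-1)^{m_f+1}$. Euler's formula gives
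\begin{equation}\label{eq:euler}
\sum_f(m_f-1)=2|B|-n-1 .
\end{equation}

\begin{lemma}\label{lem:signs}
If $F$ is real and no entry vanishes, then at least $n+1$ outer corners carry a sign change. Consequently the sequence $x_i=(-1)^{\lfloor i/2\rfloor}\lambda_i$, $1\le i\le 2n$, changes sign at most $n-1$ times.
\end{lemma}
\begin{proof}
Every list has at least two sign changes. By parity, a face $f$ contains at most $m_f-1$ of them. Now use \eqref{eq:euler}. The outer corner formed by $\lambda_i$ and $\lambda_{i+1}$ carries a sign change exactly when $x_ix_{i+1}>0$.
\end{proof}

\begin{lemma}\label{lem:indep}
Assume \textup{(C1)} and \textup{(C2)}, and let $w,w'$ be the white vertices of a corner in an inner face. Then $F(w)$ and $F(w')$ can be prescribed arbitrarily among the solutions of $KF=0$ on $B_\inn$.
\end{lemma}
\begin{proof}
By (C2) and Hall's theorem, some matching of $G-w-w'$ covers $B_\inn$. By (C1), $G$ has a dimer cover, so some matching of $G-w-w'$ covers $W\setminus\{w,w'\}$. By the Mendelsohn--Dulmage theorem~\cite{LP}, one matching covers both sets. It misses exactly two black vertices, both on the boundary. By Kasteleyn's theorem the corresponding minor is nonzero. So the submatrix of $K$ with rows $B_\inn$ and columns $W\setminus\{w,w'\}$ is surjective.
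\end{proof}

\subsection{The response matrix}
Suppose that $G_\inn$ has a dimer cover, and let $\Lambda=(\Lambda_{jk})$ be the Schur complement in $K$ of its inner block. Then $F^\circ$ and $F^\bullet$ are determined by their boundary values, and these range over the complexifications of the real spaces
\[
C(\Lambda)=\Big\{\lambda:\lambda_j=\sum_k\Lambda_{jk}\lambda_k\Big\},\qquad C'(\Lambda)=\Big\{\mu:\mu_k=\sum_j\Lambda_{jk}\mu_j\Big\}.
\]
The two spaces are the annihilators of each other for the form $\sum_i(-1)^i\lambda_i\mu_i$. If $\Lambda$ is invertible, then $C'(\Lambda)=C(\Lambda^{-\top})$. Let $\PP$ be the open set of invertible matrices with
\[\Lambda_{jk}>0\quad\text{and}\quad(\Lambda^{-\top})_{jk}>0\qquad\text{for }j<k<j+2n .\]

We single out one element of $\PP$. Let $C_0$ be the space of sequences $\lambda_i=(-1)^{\lfloor i/2\rfloor}x(\pi i/n)$, where $x$ is a real trigonometric polynomial with frequencies $-\frac{n-1}2,-\frac{n-3}2,\dots,\frac{n-1}2$. A nonzero $x$ has at most $n-1$ zeros per period. A product of two such polynomials has the same sum over the even and over the odd points $\pi i/n$. Therefore
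\begin{equation}\label{eq:C0}
\begin{gathered}
\text{a nonzero $\lambda\in C_0$ has at most $n-1$ zeros per period,}\\
\sum_i(-1)^i\lambda_i\lambda'_i=0\quad\text{and}\quad\sum_i\lambda_i\lambda_{i+1}=0\qquad\text{for }\lambda,\lambda'\in C_0 .
\end{gathered}
\end{equation}
Trigonometric interpolation gives $C_0=C(\Lambda^0)$ with $\Lambda^0_{jk}=\big(n\sin\frac{\pi(k-j)}{2n}\big)^{-1}$. This matrix is orthogonal by \eqref{eq:C0}, so it lies in $\PP$. Let $\PP_0$ be its connected component in $\PP$.

\begin{lemma}\label{lem:pos}
Suppose that $G_\inn$ has a dimer cover and that none of the numbers $F(w)$, $\lambda_j$ vanishes for all solutions $F$. Then $\Lambda_{jk}\ge0$ for $j<k<j+2n$. If \textup{(C1)} and \textup{(C2)} hold, then $\Lambda\in\PP_0$.
\end{lemma}
\begin{proof}
We use two facts about the Grassmannian of $n$-planes in $\R^{2n}$. A plane lies in the totally nonnegative part $\Gr_{\ge0}$ if and only if each of its vectors changes sign at most $n-1$ times~\cite{GK}. The totally positive part $\Gr_{>0}$ is connected and dense in $\Gr_{\ge0}$~\cite{Pos}.

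Regard $C(\Lambda)$ as a plane in the coordinates $x_i$. The entries of $\Lambda^{\pm1}$ are, up to sign, ratios of Pl\"ucker coordinates, so they never vanish on $\Gr_{>0}$. Since $C_0\in\Gr_{>0}$, all planes of $\Gr_{>0}$ come from matrices in $\PP_0$. By Lemma~\ref{lem:signs} and the density of solutions without zero entries, $C(\Lambda)\in\Gr_{\ge0}$. So $\Lambda$ lies in the closure of $\PP_0$, which proves the first claim.

By Kasteleyn's theorem, the second half of (C1) says that $\Lambda$ has no zero entry. The matrix $\Lambda^{-1}$ is the boundary block of $K^{-1}$. It has no zero entry either, because deleting a black and a white vertex from the outer cycle leaves paths with even numbers of vertices. Lemma~\ref{lem:indep} gives the remaining nonvanishing hypothesis. Thus $\Lambda\in\PP\cap\overline{\PP_0}=\PP_0$.
\end{proof}

\section{Perfect t-embeddings as critical points}\label{sec:crit}

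Call a complex sequence $\lambda$ \emph{ordered} if it can be written as
\begin{equation}\label{eq:polar}
\lambda_k=\rho_ke^{\i\psi_k},\qquad\lambda_j=\i\rho_je^{\i\psi_j},
\end{equation}
with periodic $\rho_i\ge0$, with $\psi_{i+2n}=\psi_i+\pi$, and with all $\beta_i\ge0$. This is a closed condition, invariant under the action of $\GL_2^+(\R)$ on $\C$. The \emph{rank} of $\lambda$ is the dimension of the real span of its entries.

For $\Lambda\in\PP$, let $\widetilde N$ be the set of ordered sequences of rank two in $C(\Lambda)\otimes\C$. The quotient $N=\widetilde N/\GL_2^+(\R)$ is a compact subset of the Grassmannian of oriented $2$-planes in $C(\Lambda)$. Put
\[D_i=\rho_i\rho_{i+1}\cos\phi_i,\qquad\text{so that}\qquad D_k=\det(\lambda_k,\lambda_{k+1}),\quad D_j=\det(\lambda_{j+1},\lambda_j).\]

\begin{lemma}\label{lem:apriori}
If $\lambda\in\widetilde N$, then all $\rho_i>0$, and the angles can be chosen with all $|\phi_i|<\pi/2$.
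\end{lemma}
\begin{proof}
We have
\[\det(\lambda_{j\pm1},\lambda_j)=\sum_{j<k<j+2n}\Lambda_{jk}\det(\lambda_{j\pm1},\lambda_k).\]
All terms are nonnegative, and the odd entries span the plane. So the sum vanishes only if $\lambda_{j\pm1}=0$. Expanding instead the odd entry in the even ones, by means of $\Lambda^{-1}$, shows that it vanishes only if $\lambda_j=0$. Hence $D_i\ge0$, and $D_i=0$ forces $\lambda_i=\lambda_{i+1}=0$. A single zero entry would therefore spread to all entries, so every $D_i>0$.

Now each $\phi_i$ is within $\pi/2$ of some $2\pi m_i$, and $0\le\beta_i\le\pi$ gives $m_{i-1}+m_i=0$. Shifting all even angles by one multiple of $2\pi$ makes every $m_i$ zero.
\end{proof}

We always make this choice of angles. Let $\U=\U(\Lambda)\subset N$ be the set where all $\beta_i>0$. The normalization $\lambda_1=1$, $\lambda_3=\i$ and the coordinates $\lambda_5,\dots,\lambda_{2n-1}$ identify $\U$ with an open subset of $\C^{n-2}$. By Lemma~\ref{lem:apriori}, the $\GL_2^+(\R)$-invariant function
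\begin{equation}\label{eq:Phi}
\Phi=\sum_i(-1)^i\log D_i=\sum_i(-1)^i\log\cos\phi_i
\end{equation}
is smooth in a neighborhood of $N$. Its differential is $d\Phi=\sum_i(-1)^i\ell_i\,d\psi_i$.

Since $d\psi_i=\Im(d\lambda_i/\lambda_i)$, for any real periodic sequence $m$ we have
\begin{equation}\label{eq:conormal}
\sum_i(-1)^im_i\,d\psi_i=0\ \text{ on }C(\Lambda)\otimes\C\quad\Longleftrightarrow\quad(m_i\lambda_i/\rho_i^2)_i\in C'(\Lambda)\otimes\C .
\end{equation}
In particular, $\lambda$ is a critical point of $\Phi$ if and only if the sequence
\begin{equation}\label{eq:mu}
\mu_i=\ell_i\lambda_i/\rho_i^2
\end{equation}
lies in $C'(\Lambda)\otimes\C$.

\begin{lemma}\label{lem:perfectdata}
Every perfect t-embedding of any graph $G$ has a Coulomb gauge whose boundary values satisfy \eqref{eq:polar} and \eqref{eq:mu}, with $\rho_i>0$ and with the angles $\psi_i$ of its boundary polygon.
\end{lemma}
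\begin{proof}
The list at a black vertex $b$, multiplied by $-F^\bullet(b)$, is the list of sides of the face $b$. So the argument increases by the exterior angle $\pi/2+\phi_i$ across the outer corner at $o_i^*$. This says that $\arg(\lambda_{i+1}/\lambda_i)=\phi_i-(-1)^i\pi/2$. Multiplying $F^\circ$ by a constant gives \eqref{eq:polar}. Comparing \eqref{eq:side} with \eqref{eq:polygon} gives \eqref{eq:mu}.
\end{proof}

\begin{proposition}\label{prop:bijection}
Assume \textup{(C1)} and \textup{(C2)}. Then $\T\mapsto[\lambda]$ is a bijection from equivalence classes of perfect t-embeddings to critical points of $\Phi$ in $\U$.
\end{proposition}
\begin{proof}
The map is well defined by Lemma~\ref{lem:perfectdata}, and injective since $\lambda$ determines $F^\circ$. Conversely, let $[\lambda]\in\U$ be critical. Extend $\lambda$ and the sequence \eqref{eq:mu} to a Coulomb gauge. By \eqref{eq:side}, a translate of the resulting map $\T$ has the boundary polygon \eqref{eq:polygon}. We must show that $\T$ is an embedding with the right angles.

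Consider the open set of solutions $F$ whose boundary values have the form \eqref{eq:polar} with $\rho_i>0$ and $|\phi_i|<\pi/2$. For a corner $c$ let $\delta_c(F)$ be the determinant of its two entries. For a corner in an inner face this is a nonzero bilinear form in $(\Re F,\Im F)$, by Lemma~\ref{lem:indep}. Suppose first that no $\delta_c(F)$ vanishes, and let $\omega_c\in(-\pi,\pi)$ be the increment of the argument across $c$. We have three facts.
\begin{itemize}
\item The outer corners have $\omega_c=\pi/2+\phi_i>0$, with total $(n+1)\pi$.
\item Each list is a closed polygon, so its corners satisfy $\sum|\omega_c|\ge2\pi$. Equality means that the polygon is convex, and then these $\omega_c$ have one sign.
\item In a face $f$, the numbers $\pi\operatorname{sgn}\omega_c-\omega_c$ add up to an odd multiple of $\pi$, by the Kasteleyn condition. Hence $\sum|\omega_c|\le(m_f-1)\pi$, and equality forces these $\omega_c$ to have one sign.
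\end{itemize}
By \eqref{eq:euler}, all these inequalities are equalities. The incidence graph of black vertices and inner faces is connected, so all $\omega_c$ are positive. By density, $\delta_c\ge0$ on the whole open set. A bilinear form is harmonic, so the minimum principle gives $\delta_c>0$ there.

Thus the lists of $F^\circ$ are strictly convex, positively oriented polygons, and in each inner face $\sum(\pi-\omega_c)=\pi$. The same proof applies to $F^\bullet$ at the white vertices. There the outer corners are $(\mu_{k-1},-\mu_k)$ and $(-\mu_k,-\mu_{k+1})$, and again they turn by $\pi/2+\phi_i$.

So $\T$ maps every face to a positively oriented convex polygon. The angles of each color sum to $\pi$ at inner vertices and equal $\pi/2-\phi_i$ at $o_i^*$. Hence $\T$ extends to an orientation preserving local homeomorphism of a disc that maps the boundary bijectively onto a simple polygon. Such a map has degree one and is an embedding. Its edge lengths $|F^\bullet KF^\circ|$ are gauge equivalent to the weights.
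\end{proof}

\section{Existence and multiplicity}\label{sec:degree}

\subsection{Compactness}
\begin{proposition}\label{prop:compact}
For $\Lambda\in\PP$, the function $\Phi$ has no critical point in $N\setminus\U$. Consequently, the pairs $(\Lambda,[\lambda])$ with $[\lambda]\in\U(\Lambda)$ critical form a compact set when $\Lambda$ ranges over a compact subset of $\PP$.
\end{proposition}
\begin{proof}
Let $\lambda\in\widetilde N$ be critical. Since $\ell_i\ge0$, the sequence \eqref{eq:mu} is an ordered element of $C(\Lambda^{-\top})\otimes\C$. The closed polygon \eqref{eq:polygon} avoids the origin and winds once around it, so its nonzero sides are not all parallel. Hence $\mu$ has rank two. Lemma~\ref{lem:apriori}, applied to $\Lambda^{-\top}\in\PP$, gives $\ell_i>0$, that is, $\beta_i>0$.

The second claim follows because the pairs with $[\lambda]\in N$ form a compact set, near which $\Phi$ is smooth in both variables.
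\end{proof}

Therefore the Brouwer degree $\deg\Lambda$ of $\nabla\Phi$ on $\U(\Lambda)$, that is, the total index of its zeros, is defined and is constant on $\PP_0$.

\subsection{The degree}
In this subsection $\Lambda=\Lambda^0$, so that $C(\Lambda)=C'(\Lambda)=C_0$. We first determine the shape of $N$.

\begin{lemma}\label{lem:const}
Let $\lambda\in\widetilde N$. If $t$ is a real periodic sequence and $(t_i\lambda_i)\in C_0\otimes\C$, then $t$ is constant. Hence $\sum_i(-1)^i\rho_i^2\,d\psi_i=0$ is, up to a factor, the only linear relation among the $d\psi_i$.
\end{lemma}
\begin{proof}
The sequence $(t_i-\min t)\lambda_i$ is ordered and has a zero entry. By Lemma~\ref{lem:apriori} it has rank at most one. Consecutive entries of $\lambda$ are not parallel, so it has at least $n$ zeros per period. By \eqref{eq:C0} it vanishes. The second claim follows from \eqref{eq:conormal}.
\end{proof}

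Let $\mathbb A$ be the $(2n-2)$-dimensional affine space of periodic sequences $\beta$ with $\sum_j\beta_j=\sum_k\beta_k=\pi$. Let $\mathcal K\subset\mathbb A$ consist of the nonnegative sequences that come from angles with all $|\phi_i|<\pi/2$. This set is convex, and relatively open in $\{\beta\ge0\}$.

\begin{lemma}\label{lem:coords}
The map $\beta:\widetilde N/\C^*\to\mathcal K$ is a homeomorphism. Near each point it extends to a local diffeomorphism from $(C_0\otimes\C)/\C^*$ to $\mathbb A$.
\end{lemma}
\begin{proof}
If $d\beta$ kills a tangent vector, then $d\psi_i$ depends only on the parity of $i$. After subtracting a rotation, the relation of Lemma~\ref{lem:const} gives $d\psi=0$. The vector is then of the form $(t_i\lambda_i)$, so it is a multiple of $\lambda$. The dimensions agree, so $\beta$ is a local diffeomorphism, and its image is open in $\mathcal K$.

Suppose that $\lambda$ and $\lambda'$ have the same $\beta$. After a rotation, $\psi'_i=\psi_i+(-1)^i\tau$ with $|\tau|<\pi/2$. By \eqref{eq:C0},
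\[0=\Im\sum_i(-1)^i\lambda_i'\bar\lambda_i=\sin\tau\sum_i\rho_i\rho_i' .\]
So $\tau=0$, and $\lambda'$ is proportional to $\lambda$ by Lemma~\ref{lem:const}. Thus the map is injective.

It remains to show that the image is closed in $\mathcal K$. Take elements of $\widetilde N$ of norm one whose images converge to $\beta\in\mathcal K$. Along a subsequence their moduli and angles converge to those of an ordered sequence $\lambda\ne0$, with $|\phi_i|\le\pi/2$. If $\lambda$ has rank two, it is a preimage of $\beta$.

Suppose that $\lambda$ has rank one, and rotate it to be real. Then $\lambda_i\lambda_{i+1}=(-1)^i\rho_i\rho_{i+1}\sin\phi_i$, and $\phi_i=\pm\pi/2$ whenever this product is nonzero. Since $\beta\in\mathcal K$, there is $\tau$ with $|\phi_i+(-1)^i\tau|<\pi/2$ for all $i$. So every nonzero product has the sign of $-\tau$. By \eqref{eq:C0} the products sum to zero, so they all vanish. Then $\lambda$ has at least $n$ zeros per period, contradicting \eqref{eq:C0}.
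\end{proof}

Each $\beta_i$ is less than $\pi$, so at most $n-2$ of the $\beta_i$ of a given parity vanish at a point of $N$. By Lemma~\ref{lem:coords}, the differentials of the vanishing $\beta_i$ are independent. They are zero along the orbit of $\GL_2^+(\R)$, so they descend to the quotient. Hence $N$ is a compact manifold with corners of dimension $2n-4$, with interior $\U$.

For a set $I$ of odd residues modulo $2n$, let $N_I\subset N$ be the face where $\beta_i=0$ for $i\in I$. Its preimage in $\widetilde N/\C^*$ is $N_I\times(\GL_2^+(\R)/\C^*)$, as one sees by normalizing $\lambda_1=1$, $\lambda_2=\i$. This preimage is homeomorphic to a convex subset of $\mathcal K$, so $N_I$ is empty or contractible. It is nonempty whenever $|I|\le n-2$: choose the even angles with increments in $[0,\pi)$ vanishing on $I$, and put $\psi_k=(\psi_{k-1}+\psi_{k+1})/2$. Writing $N^-=\bigcup_kN_{\{k\}}$, inclusion--exclusion gives
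\begin{equation}\label{eq:chi}
\chi(N)-\chi(N^-)=\sum_{m=0}^{n-2}(-1)^m\binom nm=(-1)^n(n-1).
\end{equation}

\begin{proposition}\label{prop:degree}
We have $\deg\Lambda=(-1)^n(n-1)$ for all $\Lambda\in\PP_0$.
\end{proposition}
\begin{proof}
It suffices to treat $\Lambda^0$. Fix a boundary point of $N$ and let $I=\{i:\beta_i=0\}$. We claim that there is no identity
\[d\Phi=\sum_{i\in I}(-1)^it_i\,d\beta_i\qquad\text{with all }t_i\ge0 .\]
Otherwise put $t_i=0$ for $i\notin I$. Lemma~\ref{lem:const} gives a constant $c$ with
\[\ell_i-t_{i+1}+t_{i-1}=c\rho_i^2\qquad\text{for all }i .\]
Summing over $i$ shows that $c>0$. But at an index with $i\in I$ and $i-1\notin I$ the left side is $-t_{i+1}\le0$. This proves the claim.

By Farkas' lemma and the independence of the $d\beta_i$, $i\in I$, some tangent vector $V$ satisfies $d\Phi(V)<0$ and $(-1)^id\beta_i(V)>0$ for all $i\in I$. These conditions are open and convex. A partition of unity therefore gives a vector field $V$ on $N$ that equals $-\nabla\Phi$ near the critical set and has $d\Phi(V)<0$ off that set. It points strictly outward along the odd facets and strictly inward along the even ones.

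So $N$ is an isolating block for $V$ with exit set $N^-$. The Poincar\'e--Hopf formula for isolating blocks~\cite{McC} states that the total index of $V$ in $N$ is $(-1)^{\dim N}(\chi(N)-\chi(N^-))$. Since $\dim N$ is even, the proposition follows from \eqref{eq:chi}.
\end{proof}

Lemma~\ref{lem:pos} and Propositions~\ref{prop:bijection}, \ref{prop:compact} and~\ref{prop:degree} prove (iii)$\Rightarrow$(ii) in Theorem~\ref{thm:main}. They also prove all of Theorem~\ref{thm:count} except its last sentence.

\subsection{Generic weights}
Suppose that $\lambda$ has all $\rho_i>0$, $|\phi_i|<\pi/2$ and $\beta_i>0$. Put $E_i=\det(\lambda_{i-1},\lambda_{i+1})>0$. Then
\begin{equation}\label{eq:r}
\lambda_j=r_j\lambda_{j+1}-r_j'\lambda_{j-1},\qquad r_j=\frac{D_{j-1}}{E_j},\quad r_j'=\frac{D_j}{E_j},\qquad \Phi=\sum_j\log\frac{r_j'}{r_j}.
\end{equation}
Let $S$ be the matrix with $S_{j,j+1}=r_j$, $S_{j,j-1}=-r'_j$ and no other nonzero entries in a period. Put $L=\Lambda-S$, so that $\sum_kL_{jk}\lambda_k=0$.

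\begin{lemma}\label{lem:kernel}
If $\Lambda\in\PP$ and $[\lambda]\in\U$, then $\ker L$ is spanned by $(\Re\lambda_k)$ and $(\Im\lambda_k)$.
\end{lemma}
\begin{proof}
In suitable real coordinates, $\lambda_k=p_k\cdot(1,y_k)$ for $0<k<2n$, with $p_k>0$ and $y_k$ increasing. Let $h\in\ker L$ be real. Choose $j$ at which the polygonal line through the points $(y_k,h_k/p_k)$ has its largest slope, between $y_{j-1}$ and $y_{j+1}$. Subtract a real-linear function of $\lambda$ from $h$ so that $h_{j\pm1}=0$. The polygonal line is now nonincreasing. By antiperiodicity, $h_k\le0$ for $j<k<j+2n$. Since $0=(Lh)_j=\sum_k\Lambda_{jk}h_k$, we get $h=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:count}]
Keep the odd entries of $\lambda$ fixed. Increasing the weight of an edge of the outer cycle by $\varepsilon$ increases exactly one of the numbers $r_j,r'_j$ by $\varepsilon$. So the derivatives of $d\Phi$ with respect to these $2n$ weights are nonzero multiples of $dr_j$ and $dr'_j$.

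A tangent vector killed by all these forms lies in $\ker L\otimes\C$ and vanishes at $k=1,3$. By Lemma~\ref{lem:kernel} it is zero. Thus $\nabla\Phi$ is a submersion as a function of the weights and of $[\lambda]$. By Sard's theorem, all critical points are nondegenerate for almost all weights. By Proposition~\ref{prop:compact}, such weights form an open set and have finitely many critical points. Each has index $\pm1$, so there are at least $n-1$.
\end{proof}

\section{Necessity of the matching conditions}\label{sec:nec}

We prove (i)$\Rightarrow$(iii) in Theorem~\ref{thm:main}; the implication (ii)$\Rightarrow$(i) is trivial. Fix a perfect t-embedding of $G$, with the gauge of Lemma~\ref{lem:perfectdata}.

\begin{lemma}\label{lem:nec1}
The graph $G_\inn$ has a dimer cover, and \textup{(C2)} holds.
\end{lemma}
\begin{proof}
Let $h:W\to\R$ vanish on the boundary and satisfy $Kh=0$ on $B_\inn$. We show that $h=0$. Fix $j$, and let $F=\Im(e^{-\i\theta}F^\circ)$ with a generic $\theta\in(\psi_{j-1},\psi_{j+1})$. The boundary values of $F$ are positive at all $k$ with $j<k<j+2n$.

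For the function $F+th$, each black boundary vertex other than $o_j$ therefore has exactly one outer sign change. By Lemma~\ref{lem:signs}, both outer corners at $o_j$ carry a sign change. This means that $(KF)(o_j)+t(Kh)(o_j)>0$ for all but finitely many real $t$. Hence $(Kh)(o_j)=0$.

So the form $F^\bullet(b)K(b,w)h(w)$, extended by zero to the boundary sides, is closed around every face of $G^*$. Its primitive sends the boundary to a point and each black face into a line. It sends a white face $w$ to its image under $\T$ multiplied by $h(w)/F^\circ(w)$, up to translation. The signed areas of these images add up to zero, so $h=0$. Thus the inner block of $K$ is invertible, and $G_\inn$ has a dimer cover.

Let $Y\subset B_\inn$ be nonempty, with set of neighbors $Y'$. The rows of $K$ indexed by $Y$ are independent, so their common kernel in $\R^{Y'}$ has dimension $|Y'|-|Y|$. This kernel contains the restrictions of $\Re F^\circ$ and $\Im F^\circ$. These are independent, because the sides of a face in $Y$ are not all parallel. So $|Y'|\ge|Y|+2$. The argument for white vertices is the same.
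\end{proof}

Now $\Lambda$ is defined, and $\Lambda_{jk}\ge0$ for $j<k<j+2n$ by Lemma~\ref{lem:pos}. It remains to prove the following.

\begin{proposition}
If $\Lambda$ has a zero entry, then $G$ is a cycle.
\end{proposition}
\begin{proof}
Fix a dimer cover of $G_\inn$. Direct its edges from white to black, and all other edges of $G$ from black to white. By a \emph{path} we mean a directed path all of whose vertices, except possibly its ends, are inner. By Kasteleyn's theorem, $\Lambda_{jk}\ne0$ exactly when there is a path from $o_j$ to $o_k$.

\emph{Step 1: a block of zeros.} Suppose that $\Lambda_{j_0k_0}=0$, where $k_0<j_0<k_0+2n$. Let $p$ and $q$ be the least and the greatest odd index in $(k_0,k_0+2n)$ reached by a path from $o_{j_0}$. Then $p<j_0<q$ and $q-p\le2n-4$; in particular $n\ge3$.

Let $p<j<q<k<p+2n$. By planarity, a path from $o_j$ to $o_k$ would meet one of the paths from $o_{j_0}$ to $o_p$ and $o_q$. This would give a path from $o_{j_0}$ to $o_k$, which does not exist. So $\Lambda_{jk}=0$ in this range.

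\emph{Step 2: $L=0$.} Define $L=\Lambda-S$ by \eqref{eq:r}. Formula \eqref{eq:mu} reads $\mu_i=E_i\lambda_i/(D_{i-1}D_i)$. Hence
\[\sum_jS_{jk}\mu_j=\frac{\lambda_{k-1}}{D_{k-1}}-\frac{\lambda_{k+1}}{D_k}=\mu_k .\]
So we have both
\begin{equation}\label{eq:two}
\sum_kL_{jk}\lambda_k=0\qquad\text{and}\qquad\sum_jL_{jk}\mu_j=0 .
\end{equation}
In the range $j<k<j+2n$ the entries $L_{jk}$ are nonnegative, except possibly the \emph{adjacent} ones, with $k=j+1$ or $k=j+2n-1$.

Tensor the second relation in \eqref{eq:two} with $\lambda_k$, over $\R$, and sum over $p\le k\le q$. By Step 1 and the first relation, the rows $p<j<q$ contribute nothing. With $j_1=q+1-2n<j_2=p-1$ we obtain
\[\sum_{j_1\le j\le j_2}\ \sum_{p\le k\le q}L_{jk}\,\mu_j\otimes\lambda_k=0 .\]
The only adjacent positions here are $(j_2,p)$ and $(j_1,q)$. Apply the two functionals
\[\det(\,\cdot\,,\mu_{j_2})\otimes\det(\,\cdot\,,\lambda_q)\qquad\text{and}\qquad\det(\mu_{j_1},\,\cdot\,)\otimes\det(\lambda_p,\,\cdot\,).\]
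Both are nonnegative on every $\mu_j\otimes\lambda_k$ in the sum, and both vanish at the two adjacent positions. At every other position at least one of them is positive. So all other entries $L_{jk}$ in the sum vanish. The two remaining tensors are independent, so $L_{j_2p}=0$ too.

If one adjacent entry of a row of $L$ vanishes, take the determinant of the first relation in \eqref{eq:two} with the vector $\lambda_k$ at the other adjacent position. All terms have one sign, so the whole row vanishes. The same holds for columns, by the second relation. Starting from $L_{j_2p}=0$ and going around the boundary, we get $L=0$.

\emph{Step 3.} Hence paths join $o_j$ only to $o_{j\pm1}$. In particular the outer cycle has no chord. Suppose that $wb$ is an edge of the cover of $G_\inn$. Let $Y$ be the set of inner black vertices reached from $b$, including $b$. The inner neighbors of $Y$ are just its partners in the cover. By (C2), $b$ reaches two white boundary vertices. In the same way $w$ is reached from two black boundary vertices. Each of these black vertices is then a neighbor of both white ones on the outer cycle, which is impossible for $n\ge3$. So there are no inner vertices.
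\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Perfect t-embeddings of hexagons}\label{sec:hex}

From now on $k,l,m$ are indices modulo $3$. Put $X_k=s-a_k$ and $\mathbf 1=(1,1,1)$. We use the multi-index notation $|x|$, $x!$, $\xi^x$, and write $[\xi^x]$ for a coefficient.

\subsection{The reduced hexagon}
The inner white vertices of $H_a$ are the $x\in\mathbb Z^3$ with $|x|=s-1$ and $0\le x_k<X_k$. The inner black vertices are the $y$ with $|y|=s-2$ and the same bounds. The vertex $y$ is adjacent to $y+e_m$ if $y_m<X_m-1$, and to the boundary vertex $w_m$ otherwise. The vertex $x$ is adjacent to the boundary vertex $b_l$ if $x_l=0$.

We orient the plane so that $e_1,e_2,e_3$ are in counterclockwise order. The outer cycle is then $w_1,b_3,w_2,b_1,w_3,b_2$. The hexagonal faces are labeled by points $v$ with $|v|=s$. The dual of the edge from $y$ to $x=y+e_m$ goes from $x+e_{m+1}$ to $x+e_{m+2}$.

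\begin{lemma}
The graph $H_a$ satisfies \textup{(C1)} and \textup{(C2)}.
\end{lemma}
\begin{proof}
Tilings of the inner hexagon are plane partitions in a box, and each cube of the box can be added to some plane partition. So every edge of the connected graph $G_\inn$ lies in a dimer cover. By~\cite[Theorem 4.1.1]{LP}, $G_\inn$ still has a dimer cover after any black and any white vertex are deleted, and every nonempty proper subset $Y\subset B_\inn$ has more than $|Y|$ inner neighbors. Each boundary vertex has an inner neighbor, so (C1) follows.

Condition (C2) follows if $Y=B_\inn$ or if $Y$ has a boundary neighbor. Otherwise take $y\in Y$ with $y_1$ minimal. Then $y+e_2$ and $y+e_3$ are neighbors of $Y$ outside $Y+e_1$. The central symmetry exchanges the colors.
\end{proof}

By Theorem~\ref{thm:main}, this proves the first claim of Theorem~\ref{thm:hex}. From now on all weights are $1$.

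\subsection{Exact formulas}
Let $K=1$ on inner edges, $K(y,w_m)=(-1)^{y_{m+1}}$ and $K(b_l,x)=(-1)^{x_{l+1}}$. For $k\ne l$ let $K(b_l,w_k)=(-1)^{x_{l+1}+x_{k+1}}$, where $x$ is the point with $|x|=s-1$, $x_l=0$ and $x_k=X_k$. The product of the signs is $-1$ on each quadrilateral face, so $K$ is a Kasteleyn matrix. It differs from the one of Section~\ref{sec:gauge} by signs at vertices.

For variables $\xi_1,\xi_2,\xi_3$ put $\alpha_k=\xi_{k+1}-\xi_{k+2}$ and $\Delta=\prod_k\alpha_k^{a_k}$. Define
\[
u_k(x)=a_k\,x!\,[\xi^x]\frac{\Delta}{\alpha_k},\qquad \tilde u_l(y)=-\frac{a_l\,(X-\mathbf 1-y)!}{s!\,a!}\,[\xi^y]\frac{\Delta}{\alpha_l\xi_l}.
\]
The polynomial $\Delta$ is the classical generating function of Wigner's $3j$-symbols.

\begin{lemma}\label{lem:exact}
These functions extend to the boundary so that $Ku_k=0$ on $B_\inn$ and $K^\top\tilde u_l=0$ on $W_\inn$. On the boundary, $u_k$ is nonzero only at $w_k$, and $\tilde u_l$ only at $b_l$. Moreover
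\[
\tilde u_l(b_l)\,(Ku_k)(b_l)=u_k(w_k)\,(K^\top\tilde u_l)(w_k)=M_{lk},
\]
where $M_{lk}=1$ for $k\ne l$, and $M_{ll}=-p_l$ with $p_l=a_l/(X_l+1)$.
\end{lemma}
\begin{proof}
The polynomial $\Delta/\alpha_k$ is killed by $\partial_1+\partial_2+\partial_3$, so $\sum_mu_k(y+e_m)=0$. Its degree in $\xi_m$ is $X_m-1$ for $m\ne k$, and its coefficient of $\xi_k^{X_k}$ is $\pm\alpha_k^{a_k-1}$. So on $\{x_m=X_m\}$ the function $u_k$ is $(-1)^{x_{m+1}}$ times a constant, which is nonzero only for $m=k$. We take this constant as $u_k(w_m)$.

The substitution $\xi\mapsto1/\xi$ shows that $\tilde u_l(y)$ is a constant multiple of $u_l(X-\mathbf 1-y)$. This gives the corresponding claims for $\tilde u_l$. The coefficient of $\xi_l^{-1}$ gives
\[\tilde u_l(b_l)=(-1)^{a_l}\frac{X_l!\,a_l!}{s!\,a!}.\]
By the beta integral,
\[
(Ku_k)(b_1)=\sum_{x_1=0}(-1)^{x_2}u_k(x)=a_k\,s!\int_0^1\frac{\Delta}{\alpha_k}(0,-t,1-t)\,dt=(-1)^{a_1}\frac{s!\,a_2!\,a_3!}{X_1!}\,M_{1k},
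\]
because $\alpha=(-1,1-t,t)$ at this point. The cases $l=2,3$ follow by cyclic symmetry. The two products in the lemma are equal since both are $\tilde u_l^\top Ku_k$.
\end{proof}

Thus every Coulomb gauge has the form
\[F^\circ=\sum_kc_ku_k,\qquad F^\bullet=\sum_l\tilde c_l\tilde u_l ,\]
and $\Lambda$ is obtained from $M$ by rescaling rows and columns. Such a rescaling changes $\Phi$ only by a constant and preserves \eqref{eq:mu}. So we may work with $M$, with its signs adjusted so that it lies in $\PP$. Then $(\lambda_1,\lambda_3,\lambda_5)=(c_1,-c_2,c_3)$. On $\U$ the three numbers $\det(c_k,c_{k+1})$ have the same strict sign. At a critical point the same holds for $\det(\tilde c_l,\tilde c_{l+1})$.

\begin{proof}[End of the proof of Theorem~\ref{thm:hex}]
A point of $\U$ is determined by the relation $\sum_kq_kc_k=0$, with $q_k>0$ up to a common factor. The value of $\lambda$ at $b_l$ is, up to sign,
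\[c_{l+1}+c_{l+2}-p_lc_l=\Big(1+p_l\frac{q_{l+1}}{q_l}\Big)c_{l+1}+\Big(1+p_l\frac{q_{l+2}}{q_l}\Big)c_{l+2}.\]
Define $\nu_{l+2}$ and $\tau_{l+2}$ by $e^{-\nu_{l+2}}=\sqrt{p_lp_{l+1}}<1$ and $e^{\tau_{l+2}}=\sqrt{p_l/p_{l+1}}\,q_{l+1}/q_l$. By \eqref{eq:r},
\[
\Phi=\sum_k\log\frac{1+e^{\tau_k-\nu_k}}{1+e^{-\tau_k-\nu_k}}\qquad\text{on the plane }\tau_1+\tau_2+\tau_3=0 .
\]
We find the critical points in this whole plane. The $k$-th term has derivative $1-\sinh\nu_k/(\cosh\nu_k+\cosh\tau_k)$. So $\tau$ is critical exactly when, for some $\varkappa>1$,
\[\cosh\tau_k=\varkappa\sinh\nu_k-\cosh\nu_k,\qquad k=1,2,3 .\]

Say $\nu_1\le\nu_2\le\nu_3$. For $\varkappa\ge\coth(\nu_1/2)$ these equations define $t_k(\varkappa)=|\tau_k|$, with $t_1\le t_2\le t_3$. The constraint becomes $t_3=t_1+t_2$. We have $t_k'=(\varkappa^2-2\varkappa\coth\nu_k+1)^{-1/2}$, so $t'_3\le t_2'$ and $t_1'>0$. Hence $t_3-t_2-t_1$ decreases strictly from a nonnegative value to $-\infty$, and it has exactly one zero.

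The critical points are therefore $\pm(t_1,t_2,-t_3)$. They coincide exactly when all $\nu_k$ are equal, that is, when $a_1=a_2=a_3$. In that case the unique critical point lies in $\U$, since the degree is nonzero. Otherwise $t_2>0$. The second derivative of the $k$-th term has the sign of $\tau_k$, so the Hessian is nonzero in the direction $(1,-1,0)$. Each of the two points then has index $0$ or $\pm1$. The degree on $\U$ is $-2$, so both lie in $\U$.
\end{proof}

\section{Scaling limit and structural rigidity}\label{sec:limit}

\subsection{Saddle point analysis}\label{sec:saddle}
The description of the saddle points below by a triangle in $\R^3$ is the classical one for $3j$-symbols, see~\cite{PR}. We give the estimates that we need in full.

Let $v\in\R^3$ satisfy $|v|=s$ and $0<v_k<X_k$. Suppose that the numbers $\sqrt{v_k(X_k-v_k)}$ are the sides of a nondegenerate triangle. Up to a common rotation there is a unique $\xi\in\C^3$ with
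\begin{equation}\label{eq:saddle}
|\xi_k|^2=\frac{v_k}{X_k-v_k},\qquad\sum_k(X_k-v_k)\xi_k=0,\qquad\sigma:=\Im(\alpha_1\bar\alpha_2)>0 .
\end{equation}
Put $\zeta=\alpha_1/\alpha_2\in\HH$ and $\Pi=\prod_k(X_k-v_k)$.

Let $\mathbf n_k$ be the unit vector in $\R^3$ with stereographic coordinate $\xi_k$. The vector $X_k\mathbf n_k$ has horizontal part $2(X_k-v_k)\xi_k$ and vertical part $2v_k-X_k$. So these three vectors are the sides of a triangle with side lengths $X_k$. Seen from this triangle, the vertical direction ranges over an open hemisphere. The point $v$ is an affine function of its projection to the plane of the triangle, and $\zeta$ is its cross-ratio with the three $\mathbf n_k$. Hence $v/s$ ranges over the interior of the inscribed ellipse, and $\zeta$ is a diffeomorphism of this region onto $\HH$. Everything depends smoothly on $a/s$. The objects $\mathcal D$ and $\zeta$ of Theorem~\ref{thm:limit} are those of the limiting shape.

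\begin{lemma}\label{lem:asym}
For each face $v$ with $v/s$ in a compact subset of $\mathcal D$ there is $\kappa\in\C^*$ with the following property. Put $\kappa_y=\kappa\xi^{v-y}$, with $\xi$ given by \eqref{eq:saddle}. Uniformly in $v$, and for bounded $y-v$,
\begin{align*}
u_k(y+e_m)&=a_k\,y!\,\Big(2\Re\frac{\kappa_yv_m}{\xi_m\alpha_k}+o(s|\kappa|)\Big),\\
\tilde u_l(y)&=-\frac{a_l\,(X-\mathbf 1-y)!}{s!\,a!}\Big(2\Re\frac{\kappa_y}{\alpha_l\xi_l}+o(|\kappa|)\Big),\\
y!\,(X-\mathbf 1-y)!\,|\kappa_y|^2&\sim\frac{s!\,a!\,s^2}{4\pi\sigma\Pi^2}.
\end{align*}
\end{lemma}
\begin{proof}
For arbitrary $\xi\in\C^3$ put
\[Q_k=\frac{X_{k+1}X_{k+2}\,|\alpha_k|^2}{s(1+|\xi_{k+1}|^2)(1+|\xi_{k+2}|^2)}=\frac{X_{k+1}X_{k+2}(1-\mathbf n_{k+1}\cdot\mathbf n_{k+2})}{2s}.\]
Then $\sum_kQ_k=s-\|\sum_kX_k\mathbf n_k\|^2/(4s)$. The function $|\Delta|^2\prod_k(1+|\xi_k|^2)^{-X_k}$ is a constant multiple of $\prod_k(Q_k/a_k)^{a_k}$. The inequality of arithmetic and geometric means gives
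\begin{equation}\label{eq:amgm}
\prod_k(Q_k/a_k)^{a_k}\le\Big(1-\frac{\|\sum_kX_k\mathbf n_k\|^2}{4s^2}\Big)^s .
\end{equation}
If $\sum_kX_k\mathbf n_k=0$, the law of cosines gives $Q_k=a_k$. So the point \eqref{eq:saddle} is a global maximum of this function. At this point, therefore,
\begin{equation}\label{eq:ids}
|\alpha_k|^2=\frac{s\,a_k(X_k-v_k)}{\Pi},\qquad\xi_k\partial_k\log\Delta=v_k .
\end{equation}

Write the coefficients that define $u_k$ and $\tilde u_l$ as integrals over the torus with radii $|\xi_k|$, modulo common rotations. By \eqref{eq:amgm}, the modulus of $\Delta$ on this torus has exactly two maxima, at $\xi$ and $\bar\xi$. They are nondegenerate, because the horizontal triangle is. By \eqref{eq:ids} they are stationary points of $\Delta\xi^{-v}$. Away from them $\Delta/\alpha_k$ is exponentially smaller. Laplace's method gives the first two formulas, with
\[|\kappa|^2=\frac{|\Delta\xi^{-v}|^2}{4\pi^2|\det\mathsf H|},\]
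where $\mathsf H$ is the Hessian of $\log\Delta$ in $(\log\xi_1,\log\xi_2)$.

With $h_k=a_k\xi_{k+1}\xi_{k+2}/\alpha_k^2$ we have
\begin{equation}\label{eq:hess}
\mathsf H=\begin{pmatrix}-h_2-h_3&h_3\\h_3&-h_1-h_3\end{pmatrix},\qquad\det\mathsf H=\sum_kh_kh_{k+1}=\frac{\xi_1\xi_2\xi_3}{\alpha_1\alpha_2\alpha_3}\cdot\frac{2\i\sigma\Pi}{s}.
\end{equation}
To check the last equality, write $2\i\sigma=|\alpha_2|^2\alpha_1/\alpha_2-|\alpha_1|^2\alpha_2/\alpha_1$. Insert \eqref{eq:ids} and its consequence
\[X_k-v_k=\frac{a_{k+1}\xi_{k+2}}{\alpha_{k+1}}-\frac{a_{k+2}\xi_{k+1}}{\alpha_{k+2}}.\]
This gives $2\i\sigma\Pi/s=\sum_ka_{k+1}a_{k+2}\,\xi_k\alpha_k/(\alpha_{k+1}\alpha_{k+2})$, as required.

Finally, \eqref{eq:saddle} and \eqref{eq:ids} give
\[|\Delta\xi^{-v}|^2=s^s\prod_ka_k^{a_k}v_k^{-v_k}(X_k-v_k)^{-(X_k-v_k)},\qquad|\alpha_1\alpha_2\alpha_3|=\frac{\sqrt{s^3a_1a_2a_3}}{\Pi}.\]
By Stirling's formula,
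\[y!\,(X-\mathbf 1-y)!\,|\Delta\xi^{-y}|^2\sim\frac{2\pi\,|\xi_1\xi_2\xi_3|\,s!\,a!}{\sqrt{s\,a_1a_2a_3}}.\]
Together with \eqref{eq:hess}, this proves the third formula.
\end{proof}

\subsection{Convergence}
Put $\gamma_l=a_{l+2}\alpha_{l+1}-a_{l+1}\alpha_{l+2}$ and $\omega=\alpha_1d\alpha_2-\alpha_2d\alpha_1=-\sum_k\alpha_k\xi_k\,d\log\xi_k$. Let $\omega_m$ be the value of $\omega$ when $v$ moves with velocity $e_{m+2}-e_{m+1}$.

By \eqref{eq:ids} we have $dv=\mathsf H\,d\log\xi$ when $\xi_3$ is scaled to be constant. The velocity $e_2-e_1$ thus corresponds to $d\log\xi=(h_1,-h_2,0)/\det\mathsf H$. Using also $v_l/\xi_l=\gamma_l\alpha_l/(\alpha_1\alpha_2\alpha_3)$, we find
\begin{equation}\label{eq:omega}
\omega_m=\frac{\xi_1\xi_2\xi_3}{\det\mathsf H}\,\frac{v_m}{\xi_m}=\frac{s\,\alpha_1\alpha_2\alpha_3}{2\i\sigma\Pi}\,\frac{v_m}{\xi_m},\qquad\overline{\Big(\frac1{\alpha_l\xi_l}\Big)}=\frac{\Pi\,\alpha_1\alpha_2\alpha_3}{s\,a_l\gamma_l}.
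\end{equation}

Multiply the first two formulas of Lemma~\ref{lem:asym}. By the third formula and \eqref{eq:omega},
\begin{equation}\label{eq:product}
\tilde u_l(y)\,u_k(y+e_m)=\frac{a_k}{\pi}\Im\frac{\omega_m}{\alpha_k\gamma_l}+\frac1s\Re\Big(\eta\,\frac{\kappa_y^2}{|\kappa_y|^2}\Big)+o(1/s),
\end{equation}
where $\eta$ is bounded and does not depend on $y$. One step in the direction $e_{m+2}-e_{m+1}$ rotates $\kappa_y^2$ by the angle $2\arg(\xi_{m+1}/\xi_{m+2})$. This angle stays away from $2\pi\mathbb Z$, because the horizontal triangle is nondegenerate.

The sum of the second term of \eqref{eq:product} over $R$ consecutive steps is therefore $O(1/s)$, uniformly in $R$. Letting first $s\to\infty$ and then $R\to\infty$, we see that this term contributes $o(1)$ along any lattice segment over a compact subset of $\mathcal D$. The first term is a value of the $1$-form
\begin{equation}\label{eq:form}
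\frac{a_k}\pi\Im\frac{\omega}{\alpha_k\gamma_l}=\frac{M^\infty_{lk}}{\pi}\,d\arg\frac{\alpha_k}{\gamma_l},\qquad\text{where }M^\infty_{ll}=-\frac{a_l}{X_l}\text{ and }M^\infty_{lk}=1\text{ for }k\neq l .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:limit}, parts \textup{(1)} and \textup{(2)}]
We now let $a_k$ denote the limit of $a_k/s$ in all limiting expressions. Then $M\to M^\infty$. The inverse of $M^\infty$ has off-diagonal entries $(1-a_k)(1-a_l)$ and diagonal entries $-a_l(1-a_l)$. So, with its signs adjusted, $M^\infty$ lies in $\PP$.

Normalize $c_1=1$ and $c_2=-\i$. By Proposition~\ref{prop:compact} and \eqref{eq:mu}, along a subsequence $c$, $\tilde c$ and the angles $\psi_i$ converge to those of a critical point in $\U(M^\infty)$. Let $\Omega$ be the limiting polygon. By \eqref{eq:side} and \eqref{eq:mu}, we can fix the additive constant in $\Or_s$ so that $\Or_s(o_i^*)=(-1)^i\tan\phi_i$.

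Take $\alpha=(\zeta,1,-1-\zeta)$. The forms $\alpha_1,\gamma_3,\alpha_2,\gamma_1,\alpha_3,\gamma_2$ vanish at
\[0,\qquad\frac{a_1}{a_2},\qquad\infty,\qquad-\frac{a_2+a_3}{a_2},\qquad-1,\qquad-\frac{a_1}{a_1+a_3}.\]
These points lie on $\partial\HH$ in the cyclic order of $w_1,b_3,w_2,b_1,w_3,b_2$. Let $(z,\vartheta)$ be the bounded harmonic function that equals $\lim(\T_s,\Or_s)(o_i^*)$ on the arc between the points of $o_i$ and $o_{i+1}$. In particular $\vartheta$ is real.

The primitive of \eqref{eq:form} jumps by $M_{lk}^\infty$ at the point of $b_l$ and by $-M^\infty_{lk}$ at the point of $w_k$. By \eqref{eq:side} and Lemma~\ref{lem:exact}, the sum of these forms with coefficients $\tilde c_lc_k$ is therefore $dz$. With coefficients $\tilde c_l\bar c_k$ it is $d\vartheta$. So \eqref{eq:product} proves (1) up to additive constants.

Pass to a further subsequence along which these constants converge. The constant for $\T_s$ translates the vertices of $\Omega$ into its convex hull, so it is zero. The map $\Or_s$ is $1$-Lipschitz along segments inside the polygon. Letting $\zeta$ approach one of the arcs shows that its constant is zero too. This proves (1).

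Put $g(\zeta)=\sum_ka_kc_k/\alpha_k$ and $f(\zeta)=\sum_l\tilde c_l/\gamma_l$. Since $\omega=-d\zeta$,
\[dz=-\frac1{2\pi\i}\big(f(\zeta)g(\zeta)\,d\zeta-f(\bar\zeta)g(\bar\zeta)\,d\bar\zeta\big),\]
and $d\vartheta$ is given by the same formula with $\bar c_k$ in place of $c_k$. Consequently
\begin{equation}\label{eq:metric}
|dz|^2-d\vartheta^2=\frac1{4\pi^2}\big(|f(\zeta)|^2-|f(\bar\zeta)|^2\big)\big(|g(\zeta)|^2-|g(\bar\zeta)|^2\big)\,|d\zeta|^2 .
\end{equation}
We have
\[|g(\zeta)|^2-|g(\bar\zeta)|^2=-4\sum_k\det(c_k,c_{k+1})\det\Big(\frac{a_k}{\alpha_k},\frac{a_{k+1}}{\alpha_{k+1}}\Big).\]
The three terms have the same strict sign, because $\sum_k\alpha_k=0$ and $\zeta\notin\R$. The same holds for $f$, because $\sum_la_l\gamma_l=0$. So \eqref{eq:metric} never vanishes. It is nonnegative because the origami maps are locally $1$-Lipschitz.

Thus $(z,\vartheta)$ is a conformal, harmonic, space-like immersion, so its mean curvature vanishes. Also, $z$ is a local diffeomorphism whose boundary cluster set traces $\partial\Omega$ once. By the argument principle it is a diffeomorphism onto the interior of $\Omega$. The convergence of the origami maps to $\vartheta\circ z^{-1}$ now follows from (1) and the Lipschitz property.
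\end{proof}

\subsection{Structural rigidity}
\begin{proof}[Proof of Theorem~\ref{thm:limit}, part \textup{(3)}]
The maps $\T_s$ are embeddings. By (1) and (2), the faces that meet a compact subset of the interior of $\Omega$ therefore lie over a compact subset of $\mathcal D$.

Consider the three values of $F^\circ$ around a black vertex $y$. By Lemma~\ref{lem:asym}, up to a common factor and errors $o(1)$, they are the images of the numbers $\frac{\kappa_y}{|\kappa_y|}\frac{v_m}{s\xi_m}$ under the real-linear map
\[t\mapsto t\,\frac{g(\zeta)}{\alpha_2}+\bar t\,\frac{g(\bar\zeta)}{\bar\alpha_2},\]
where $\alpha_2$ is taken at the saddle point. These numbers are the sides of a uniformly nondegenerate triangle, since $v_m/\xi_m=(X_m-v_m)\bar\xi_m$. The map and its inverse are uniformly bounded, since $|g(\zeta)|\ne|g(\bar\zeta)|$. So the angles of black faces stay away from $0$ and $\pi$.

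The same argument applies to $F^\bullet$ around a white vertex. There \eqref{eq:omega} produces $f$ in place of $g$, and the triangle has sides $(X_m-v_m)\xi_m/s$.

In particular, there is no cancellation in the leading term of either gauge function. By the third formula of Lemma~\ref{lem:asym}, every edge length $|F^\bullet F^\circ|$ is comparable to $s^3\cdot s^2/\Pi^2$, and hence to $1/s$.
\end{proof}

\end{document}
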